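\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Li{\operatorname{Li}}
\def\ord{\operatorname{ord}}
\def\ve{\varepsilon}

\begin{document}
\title[The $p$-adic dilogarithm of a sixth root of unity]
{Eisenstein series, determinants and the $p$-adic dilogarithm of a sixth root of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $p$-adic dilogarithm of a primitive sixth root of unity
is non-zero for a positive proportion of the primes $p$.
For these primes the syntomic regulator is injective on $K_3(\Q(\sqrt{-3}))\otimes\Q$.
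More precisely, given any rational number, the Bernoulli value $B_{p-2}(1/3)$
differs from it modulo $p$ on a set of primes of lower density greater than $1/21$.
\end{abstract}
\maketitle

\section{Introduction}
Our aim is to show that the $p$-adic regulator on $K_3$ of $\Q(\sqrt{-3})$
is non-zero for infinitely many primes $p$.

\medskip

Let $p\geq5$ be a prime, $\zeta_6$ a primitive sixth root of unity,
and $\Li_2$ the $p$-adic dilogarithm of Coleman \cite{Co}.
The space $K_3(\Q(\sqrt{-3}))\otimes\Q$ has dimension one. It is spanned by the class
$[\zeta_6]$, whose syntomic regulator is $\pm\Li_2(\zeta_6)$ by Besser and de Jeu \cite{BdJ}.
The complex regulator of this class is half the volume of the complement of the figure-eight knot.
One expects that the $p$-adic regulator is also non-zero, for every $p$.
The question arises in the work of Balakrishnan, Dan-Cohen, Kim and Wewers
\cite{BDKW} on the thrice-punctured line, where it is tested numerically.
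The same number enters the gluing conditions for the perturbative
invariants of the figure-eight knot \cite{GSWZ}.
To our knowledge, non-vanishing was not known for any infinite set of primes.

Modulo $p$, the number $p^{-2}\Li_2(\zeta_6)$ is a unit multiple of $B_{p-2}(1/3)$,
where $B_k(x)$ is the Bernoulli polynomial (Lemma \ref{dilog-lem}).
We study this residue. It is the constant term of an Eisenstein series of
level three modulo $p$, and the next $p-1$ coefficients of that series are
reductions of rational numbers which do not depend on $p$.
We replace the constant term by a fixed rational number, and form a non-zero
determinant from the resulting power series.
Each prime at which the fixed number agrees with the true constant term
contributes a high power to this determinant (Proposition \ref{padic-prop}).
An archimedean estimate (Proposition \ref{arch-prop}) then limits the number of such primes.

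\begin{thm}[Theorem \ref{main-thm}]\label{intro-thm}
Let $\beta\in\Q$. The set of primes $p$ such that
\[
B_{p-2}(1/3)\not\equiv\beta\pmod p
\]
has lower natural density greater than $1/21$, and lower logarithmic density at least $1/10$.
\end{thm}

Thus the element $(B_{p-2}(1/3))_p$ of the ring
$\prod_p\mathbb F_p/\bigoplus_p\mathbb F_p$ is irrational.
Let $\chi$ be the non-trivial Dirichlet character modulo $3$, and $\omega$ the
Teichm\"uller character. The case $\beta=0$ gives the following.

\begin{cor}[Corollary \ref{main-cor}]
For all $p$ in a set of primes of lower density greater than $1/21$,
the number $\Li_2(\zeta_6)$ has valuation exactly $2$,
the function $L_p(s,\chi\omega^{-1})$ takes only unit values on $\Z_p$,
and the syntomic regulator is injective on $K_3(\Q(\sqrt{-3}))\otimes\Q_p$.
\end{cor}

We do not prove non-vanishing for every $p$.
Nor does the argument separate the two residue classes modulo $3$,
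so it does not decide the question of \cite{BDKW}, which concerns $p\equiv1\pmod 3$.

\medskip

The closest earlier work concerns $B_{p-3}$, the residue attached to $\zeta(3)$.
The preprint \cite{NW}, which refines a determinant of Bachmann, shows that
$p\nmid B_{p-3}$ for more than a quarter of the primes.
So the use of determinants for problems of this kind is not new.
The determinant used here is built from $q$-expansions on $X_1(3)$.
It depends on the fact that the Fricke involution produces the same factor $\chi(p)$
on the Eisenstein series of weights $p-1$ and $p-2$ (Proposition \ref{cong-prop}).
This allows one determinant to serve for split and inert primes together.

Reading a $p$-adic $L$-value from the non-constant coefficients of an Eisenstein series
goes back to Serre \cite{Se}. Eisenstein series of negative weight were used in
irrationality proofs by Beukers \cite{Beu} and Calegari \cite{Ca}.
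Our archimedean estimate is a form of the bound of Bost and Charles \cite{BC}.
Calegari, Dimitrov and Tang \cite{CDT} developed that bound in their proof that
the real number $L(2,\chi)$ is irrational. We include a proof of the version we need.

\subsection*{Notation}
We write $q=e^{2\pi i\tau}$, $\theta=q\,d/dq$ and $x_+=\max(x,0)$.
The valuation $v_p$ satisfies $v_p(p)=1$.
A series in $\Q[[q]]$ is $p$-integral if all its coefficients are.
The congruence $f\equiv g\bmod(p,q^N)$ means that the coefficients of $q^l$, $l<N$,
are $p$-integral and congruent modulo $p$.
Densities are taken relative to the set of all primes.
The lower logarithmic density of $\mathcal P$ is
$\liminf_x(\log\log x)^{-1}\sum_{p\in\mathcal P,\,p\leq x}1/p$.

\section{Eisenstein series of level three}
Throughout the paper $\beta\in\Q$ is fixed.
We call a prime $p$ \emph{admissible} if $p\geq5$ and $v_p(\beta)\geq0$.
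We call it \emph{exceptional} if moreover $B_{p-2}(1/3)\equiv\beta\pmod p$.
This section attaches eight power series to $\beta$, and compares them with
modular forms modulo $p$.

\subsection{Modular forms and the Fricke involution}
Let $M_k$ be the space of modular forms of weight $k$ on $\Gamma_1(3)$ with rational
$q$-expansion. Put
\[
a=\sum_{m,n\in\Z}q^{m^2+mn+n^2},\qquad
b=\frac{\eta(\tau)^9}{\eta(3\tau)^3}-27\frac{\eta(3\tau)^9}{\eta(\tau)^3},\qquad
D=\eta(\tau)^6\eta(3\tau)^6.
\]
These lie in $\Z[[q]]$ and have weights $1$, $3$ and $6$.
It is classical that $\bigoplus_kM_k$ is the polynomial ring $\Q[a,b]$,
and that $108D=a^6-b^2$.
For $F$ of weight $k$ we normalize the Fricke involution by
\[
F^*(\tau)=(-i\sqrt3\,\tau)^{-k}F\left(-\frac1{3\tau}\right).
\]
It is multiplicative, and $a^*=a$, $b^*=-b$, $D^*=D$.
Hence its eigenspaces $M_k^\pm$ satisfy
\begin{equation}\label{dim-eq}
\dim M_k^\pm\leq k/6+1.
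\end{equation}

Let $E_k$ be the Eisenstein series of level one with constant term $1$, and put
\[
e=\frac{\theta D}{6D}=\frac{E_2+a^2}{12}=\frac16-q+\cdots\in\tfrac16\Z[[q]].
\]
Like $E_2$, the series $e$ is transcendental over $\Q[a,b]$ (\cite[Proposition 1]{KZ}).
For $F$ of weight $k$ let $\partial F=\theta F-keF$.
We have $\partial F=\frac16F\,\theta\log(F^6/D^k)$, and
$(\theta\phi)^*=-\theta(\phi^*)$ for a modular function $\phi$. Therefore
\[
\partial M_k^\pm\subset M_{k+2}^\mp.
\]
The series $\mu=\theta e-e^2$ lies in $M_4$ by Ramanujan's formula for $\theta E_2$.
Since $\dim M_4=2$, the first two coefficients show that $\mu=-a^4/36\in M_4^+$.

For odd $k\geq3$, the space $M_k$ contains the Eisenstein series
\[
G_k=\frac{L(1-k,\chi)}2+\sum_{d,m\geq1}\chi(d)d^{k-1}q^{dm},\qquad
H_k=\sum_{d,m\geq1}\chi(m)d^{k-1}q^{dm}.
\]
With $c_k=(k-1)!/(2(-2\pi i)^k)$, they are given by the lattice sums (\cite[\S7.1]{Mi})
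\[
G_k=\frac{3^kc_k}{i\sqrt3}\sum_{(m,n)\neq0}\frac{\chi(n)}{(3m\tau+n)^k},\qquad
H_k=c_k\sum_{(m,n)\neq0}\frac{\chi(m)}{(m\tau+n)^k}.
\]
Substituting $-1/(3\tau)$ for $\tau$ gives
\begin{equation}\label{fricke-eq}
G_k^*=(-3)^{(k-1)/2}H_k.
\end{equation}
For example, $G_3=-(a^3+b)/18$ and $H_3=(a^3-b)/54$.
The constant term of $G_k$ is $-3^{k-1}B_k(1/3)/k$.
For $p\geq5$ the series $G_{p-2}$ is thus $p$-integral, and
\begin{equation}\label{const-eq}
\tfrac12L(3-p,\chi)\equiv\tfrac1{18}B_{p-2}(1/3)\pmod p.
\end{equation}

\subsection{The series $f_1,\ldots,f_8$}
\begin{defn}\label{f-def}
Put
\[
u=\sum_{d,m\geq1}\frac{\chi(d)}{d^2}q^{dm},\qquad
v=-\frac13\sum_{d,m\geq1}\frac{\chi(m)}{d^2}q^{dm},\qquad
u_\pm=\frac\beta{18}+u\pm v.
\]
With the operators $L_0=1$, $L_1=\theta+2e$ and $L_2=\theta\circ L_1$, we define
\begin{align*}
f_1&=a^6,& f_2&=abe,\\
f_3&=a^7L_0u_+,& f_4&=a^2b\,L_1u_+,& f_5&=a^3L_2u_+,\\
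f_6&=a^4b\,L_0u_-,& f_7&=a^5L_1u_-,& f_8&=b\,L_2u_-.
\end{align*}
For $k\geq3$, let $\varphi_k$ be the series obtained from $f_k$ by replacing $u_\pm$ with $1$.
\end{defn}

All these series have rational coefficients and converge for $|q|<1$.

Let $p$ be admissible. Separating the terms with $p\mid d$, we write
\[
u_\pm=u_\pm^{(p)}+p^{-2}z_\pm,\qquad z_\pm=\chi(p)u(q^p)\pm v(q^p).
\]
The series $u_\pm^{(p)}$ is $p$-integral, and
\begin{equation}\label{z-eq}
z_\pm=\left(\chi(p)\mp\tfrac13\right)q^p+O(q^{2p}).
\end{equation}
Inserting this decomposition in Definition \ref{f-def}, we get
\begin{equation}\label{dec-eq}
f_k=f_k^{(p)}+p^{-2}r_k.
\end{equation}
Here $f_k^{(p)}$ is $p$-integral, $r_k\in q^p\Q[[q]]$, and $r_1=r_2=0$.

\begin{prop}\label{cong-prop}
Let $p$ be admissible, and put $\ve=\chi(p)$.
\begin{enumerate}
\item For $k=1,2$, the series $f_k^{(p)}$ is congruent modulo $p$ to a $p$-integral
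element of $M_{p+5}^\ve$. If $p$ is exceptional, this holds for all $k$.
\item Take the sign $+$ for $k=3,4,5$ and the sign $-$ for $k=6,7,8$. Then
\[
r_k\equiv\varphi_kz_\pm\mod(p,q^{p^2}),
\]
and $\varphi_k$ is congruent modulo $p$ to a $p$-integral element of $M_{2p+5}^\pm$.
\end{enumerate}
\end{prop}
\begin{proof}
We have $E_{p-1}\equiv1$ and
$E_{p-1}^*=(-3)^{(p-1)/2}E_{p-1}(3\tau)\equiv\ve$ modulo $p$. Hence
\[
A=\tfrac12(E_{p-1}+\ve E_{p-1}^*)\in M_{p-1}^\ve
\]
satisfies $A\equiv1$ and $\partial A\equiv e$.
The forms $a^6A$ and $ab\,\partial A$ prove (1) for $k=1,2$.

Suppose that $p$ is exceptional, and put
\[
U_\pm=G_{p-2}\pm\ve G_{p-2}^*\in M_{p-2}^{\pm\ve}.
\]
By \eqref{fricke-eq} we have $\ve G_{p-2}^*\equiv-\frac13H_{p-2}$.
Moreover $d^{p-3}$ is congruent to $d^{-2}$ if $p\nmid d$, and to $0$ otherwise.
Together with \eqref{const-eq}, this shows that $U_\pm\equiv u_\pm^{(p)}$.
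If $F$ is a $p$-integral form of weight congruent to $-2$ modulo $p$, then
\begin{equation}\label{L-eq}
\partial^jF\equiv L_jF\pmod p\qquad(j=0,1,2).
\end{equation}
So $f_3^{(p)},\ldots,f_8^{(p)}$ are congruent to
\[
a^7U_+,\quad a^2b\,\partial U_+,\quad a^3\partial^2U_+,\quad
a^4b\,U_-,\quad a^5\partial U_-,\quad b\,\partial^2U_-.
\]
Each of these has weight $p+5$ and sign $\ve$. This proves (1).

Modulo $q^{p^2}$, the series $z_\pm$ is $p$-integral and $\theta z_\pm$ is divisible by $p$.
Thus $L_jz_\pm\equiv L_j(1)z_\pm$, which is the first assertion of (2).
For the second, apply \eqref{L-eq} to $A^2\in M_{2p-2}^+$, and replace $U_\pm$
with $A^2$ in the six forms above.
\end{proof}

\subsection{Orders of vanishing}
Put $t=D/a^6=q+O(q^2)$.

\begin{lem}\label{indep-lem}
The series $f_1,\ldots,f_8$ are linearly independent over $\C(t)$.
\end{lem}
\begin{proof}
The coefficients are rational, so we may work over $\Q(t)$.
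Suppose that $\sum g_kf_k=0$, where the $g_k\in\Z[a^6,D]$ are forms of one weight. Put
\[
\Phi_+=g_3\varphi_3+g_4\varphi_4+g_5\varphi_5,\qquad
\Phi_-=g_6\varphi_6+g_7\varphi_7+g_8\varphi_8.
\]
Multiply the relation by $p^2$, where $p$ is admissible.
Then \eqref{z-eq}, \eqref{dec-eq} and Proposition \ref{cong-prop} (2) give
\[
\left(\chi(p)-\tfrac13\right)\Phi_++\left(\chi(p)+\tfrac13\right)\Phi_-\equiv0\mod(p,q^p).
\]
Let $p$ tend to infinity in each of the two classes modulo $3$.
We obtain $\Phi_++2\Phi_-=0$ and $2\Phi_++\Phi_-=0$, so $\Phi_\pm=0$.
Now $L_0(1)=1$, $L_1(1)=2e$ and $L_2(1)=2(e^2+\mu)$.
Since $e$ is transcendental over $\Q[a,b]$, we get $g_3=\cdots=g_8=0$.
For the same reason $g_1=g_2=0$.
\end{proof}

\begin{lem}\label{ode-lem}
The $\Q(t)$-span of $f_1/a^5,\ldots,f_8/a^5$ is stable under $d/dt$.
\end{lem}
\begin{proof}
Let $\mathcal M_k^+=a^k\Q(t)$ and $\mathcal M_k^-=a^{k-3}b\,\Q(t)$ be the spaces of
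meromorphic forms of weight $k$ and given sign.
We assign the types $(-1,+)$, $(1,-)$ and $(2j-2,\pm(-1)^j)$ to the series
$1$, $e$ and $L_ju_\pm$ respectively. Put
\[
N_k^\ve=\sum_y\mathcal M_{k-l}^{\ve\delta}\,y,
\]
where $y$ runs over these eight series and $(l,\delta)$ is the type of $y$.
The span in question is $N_0^+$.

We claim that $(\theta-ke)N_k^\ve\subset N_{k+2}^{-\ve}$.
By the Leibniz rule it suffices to treat the eight generators. We have
\[
(\theta+e)1=e,\quad(\theta-e)e=\mu\cdot1,\quad
(\theta+2e)L_0=L_1,\quad\theta L_1=L_2,
\]
and a direct expansion gives
\[
(\theta-2e)L_2=\theta^3+4\mu L_1+2(\partial\mu)L_0.
\]
Finally $\theta^3u_\pm=\theta Y_\pm$ with $Y_\pm=H_3\mp\frac13G_3$.
Here $Y_+=a^3/27$ and $Y_-=-b/27$, so $Y_\pm\in M_3^\pm$ and
\[
\theta^3u_\pm=(\partial Y_\pm)\cdot1+3Y_\pm\cdot e\in N_4^\mp.
\]
This proves the claim. The lemma follows, as $d/dt=(\theta t)^{-1}\theta$
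and $\theta t\in\mathcal M_2^-$.
\end{proof}

We use Shidlovskii's lemma in the following form (\cite[Chapter 3]{Sh}, \cite{BB}).
Let $y_1,\ldots,y_m$ be convergent power series in $t$ which are linearly independent over $\C(t)$,
and whose $\C(t)$-span is stable under $d/dt$.
Then there is a constant $c$ such that
$\ord_{t=0}\sum P_ky_k\leq mn+c$
for all $n$ and all polynomials $P_k$ of degree less than $n$, not all zero.

\begin{prop}\label{zero-prop}
There is an integer $c\geq0$ with the following property. For every $n\geq1$, the $8n$ series
\begin{equation}\label{col-eq}
a^{6i}D^{n-1-i}f_k\qquad(0\leq i<n,\ 1\leq k\leq8)
\end{equation}
are linearly independent over $\C$, and each non-zero element of their span
has order at most $8n+c$ at $q=0$.
\end{prop}
\begin{proof}
The series \eqref{col-eq} equals $a^{6n-1}t^{n-1-i}(f_k/a^5)$, and $a(0)=1$.
Apply Shidlovskii's lemma, using Lemmas \ref{indep-lem} and \ref{ode-lem}.
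\end{proof}

\section{Estimates for a determinant}
This section defines a non-zero rational number $\Delta_n$ and bounds it at every place.

\begin{defn}
Let $\Lambda_n$ be the set of orders at $q=0$ of the non-zero elements in the
$\C$-span of \eqref{col-eq}. It is a subset of $\{0,\ldots,8n+c\}$ with $8n$ elements.
Let $X_n$ be the square matrix whose columns list the coefficients of $q^l$, $l\in\Lambda_n$,
in the series \eqref{col-eq}. We put $\Delta_n=\det X_n$.
\end{defn}

In a basis of the span with distinct orders, this matrix becomes triangular with
non-zero diagonal. This has two consequences. First, $\Delta_n\in\Q^\times$.
Second, multiplying all the series by a power series $h$ multiplies the determinant by $h(0)^{8n}$.

\subsection{The $p$-adic valuations}
\begin{lem}\label{lin-lem}
Let $Y,Z$ be $N\times N$ matrices over $\Z_p$, and let $K\subset\Z_p^N$ be the kernel of $Z$.
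Let $\sigma$ be the rank of $Z$, and $\sigma'$ the rank of $Z$ modulo $p$.
Let $\nu$ be the dimension of the kernel of $Y\colon K/pK\to\mathbb F_p^N$. Then
\[
v_p(\det(Y+p^{-2}Z))\geq\nu-\sigma-\sigma'.
\]
\end{lem}
\begin{proof}
Write $\Z_p^N=K\oplus K'$, where $K'$ has rank $\sigma$.
Choose a basis of $K$ of which $\nu$ vectors are sent by $Y$ into $p\Z_p^N$.
Choose a basis of $K'$ of which $\sigma-\sigma'$ vectors are sent by $Z$ into $p\Z_p^N$.
Consider the images of these $N$ vectors under $Y+p^{-2}Z$.
Those coming from $K$ are integral, and $\nu$ of them are divisible by $p$.
Of the others, $\sigma-\sigma'$ have valuation at least $-1$,
and $\sigma'$ have valuation at least $-2$.
\end{proof}

For $x\geq0$ we put
\begin{align*}
s(x)&=\min\bigl(6,(8-x)_+\bigr),& s'(x)&=\min\bigl(s(x),2+2x/3\bigr),\\
g_0(x)&=(1-x/6)_+,& g_1(x)&=\bigl(7-s(x)-x/6\bigr)_+.
\end{align*}

\begin{prop}\label{padic-prop}
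Let $p$ be admissible with $p^2>8n+c$, and put $x=p/n$.
Let $j=1$ if $p$ is exceptional, and $j=0$ otherwise. Then
\[
v_p(\Delta_n)\geq n\bigl(g_j(x)-s(x)-s'(x)\bigr)-O(1),
\]
where the implied constant depends only on $c$.
\end{prop}
\begin{proof}
The decomposition \eqref{dec-eq} gives $X_n=Y+p^{-2}Z$.
Every row index is less than $p^2$, so $Y$ and $Z$ are $p$-integral.
We estimate the three numbers in Lemma \ref{lin-lem}.

The matrix $Z$ vanishes in the $2n$ columns with $k\leq2$ and in the rows with $l<p$.
Hence $\sigma\leq ns(x)+O(1)$.

The multipliers $a^{6i}D^{n-1-i}$ lie in $M_{6n-6}^+\cap\Z[[q]]$.
By Proposition \ref{cong-prop} (2), each column of $Z$ with $k\geq3$ is congruent
to the column of a series in $z_+M^+_{6n+2p-1}$ or in $z_-M^-_{6n+2p-1}$.
Reduction modulo $p$ does not increase rank, so \eqref{dim-eq} gives
$\sigma'\leq2n+2p/3+2$. Also $\sigma'\leq\sigma$. Hence $\sigma'\leq ns'(x)+O(1)$.

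By Proposition \ref{cong-prop} (1), the $2n$ columns of $Y$ with $k\leq2$ are congruent
to columns of forms in $M_{6n+p-1}^{\chi(p)}$.
So they have rank at most $n+p/6+1$ modulo $p$.
The corresponding basis vectors lie in $K$, whence $\nu\geq n-p/6-1$.
If $p$ is exceptional, the same rank bound holds for the whole of $Y$.
As $K$ has rank $8n-\sigma$, we then have $\nu\geq7n-\sigma-p/6-1$.
Since $\nu\geq0$, we get $\nu\geq ng_j(x)-O(1)$ in both cases.
\end{proof}

Note that $7-s(x)-x/6\geq0$ on $[0,42]$, and that the two terms in the definition of
$s'$ agree at $x=18/5$. The integrals over $[0,\infty)$ are therefore
\begin{equation}\label{int-eq}
\int s=30,\qquad\int s'=21.2,\qquad\int g_0=3,\qquad\int g_1=147-30=117.
\end{equation}
Put $w=g_1-g_0$. It vanishes outside $[2,42]$, and equals
$x-2$, $5x/6-1$ and $7-x/6$ on $[2,6]$, $[6,8]$ and $[8,42]$ respectively. Thus
\begin{equation}\label{w-eq}
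0\leq w\leq17/3,\qquad\int w=114.
\end{equation}
Let $\mathcal P$ be the set of admissible primes which are not exceptional.

\begin{cor}\label{lower-cor}
As $n\to\infty$,
\[
\log|\Delta_n|\geq65.8\,n^2-n\sum_{p\in\mathcal P}w(p/n)\log p-o(n^2).
\]
\end{cor}
\begin{proof}
We use $\log|\Delta_n|=\sum_pv_p(\Delta_n)\log p$.
The entries of $X_n$ have a common denominator
$d_0\operatorname{lcm}(1,\ldots,8n+c)^2$, with $d_0$ independent of $n$.
So the primes excluded from Proposition \ref{padic-prop} contribute at least
$-O(n^{3/2}\log n)$. For large $n$, the primes $p>42n$ contribute non-negative terms.
For the remaining primes we apply Proposition \ref{padic-prop}.
The error terms add up to $O(n)$. The prime number theorem gives
\[
\sum_pn\,(g_1-s-s')(p/n)\log p=n^2\int(g_1-s-s')+o(n^2),
\]
and the integral is $65.8$ by \eqref{int-eq}.
\end{proof}

\subsection{The archimedean size}\label{arch-sect}
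Put $J=1/t=a^6/D$, which is holomorphic for $0<|q|<1$.
Let $R=\exp(-\pi/4)$, and let $\lambda$ be the uniform probability measure on the circle $|q|=R$.
Put
\[
I=\iint\log|J(q)-J(q')|\,d\lambda(q)\,d\lambda(q').
\]
We show in the Appendix that $I$ is finite and that
\begin{equation}\label{num-eq}
4I-24\log R<54.38.
\end{equation}

\begin{prop}\label{arch-prop}
We have $\limsup_{n\to\infty}n^{-2}\log|\Delta_n|\leq4I-24\log R$.
\end{prop}
\begin{proof}
The series \eqref{col-eq} are $D^{n-1}J^if_k$.
Let $\xi_1,\ldots,\xi_n$ be distinct complex numbers, and put
\[
P_i(T)=\prod_{j\neq i}(T-\xi_j),\qquad V=\prod_{i<j}|\xi_i-\xi_j|.
\]
The matrix $(P_i(\xi_j))$ is diagonal, and its determinant has absolute value $V^2$.
Dividing by a Vandermonde determinant, we see that the coefficient matrix of
$P_1,\ldots,P_n$ has determinant of absolute value $V$.

Fix $\delta>0$. On the circle $|q|=R$, the positive continuous function
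\[
\Psi=\delta^{-1}|D|^{n-1}\prod_{j=1}^n\max(|J-\xi_j|,\delta)
\]
bounds every $|D^{n-1}P_i(J)|$. By solving the Dirichlet problem for $-\log\Psi$,
we find a holomorphic function $h$ without zeros on $|q|<R$,
such that $|h|$ extends continuously to the circle with values $1/\Psi$.
Since $D/q$ has no zeros and equals $1$ at $q=0$, we have $\int\log|D|\,d\lambda=\log R$. Hence
\[
-\log|h(0)|=-\log\delta+(n-1)\log R+\sum_{j=1}^n\int\log\max(|J-\xi_j|,\delta)\,d\lambda.
\]

Let $\kappa$ bound all the $|f_k|$ on the circle.
The functions $hD^{n-1}P_i(J)f_k$ are holomorphic on $|q|<R$, and are bounded by $\kappa$
by the maximum principle. So their $l$-th coefficients are at most $\kappa R^{-l}$ in absolute value.
The determinant formed from these functions, with rows indexed by $\Lambda_n$,
has absolute value $|h(0)|^{8n}V^8|\Delta_n|$. Expanding it, we get
\[
|h(0)|^{8n}V^8|\Delta_n|\leq(8n)!\,\kappa^{8n}\prod_{l\in\Lambda_n}R^{-l}.
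\]
Now $\sum_{l\in\Lambda_n}l=32n^2+O(n)$, so
\begin{multline*}
\log|\Delta_n|\leq8n\sum_{j=1}^n\int\log\max(|J-\xi_j|,\delta)\,d\lambda\\
-8\log V-24n^2\log R+O_\delta(n\log n).
\end{multline*}
The error term does not depend on the $\xi_j$.

Take $\xi_j=J(q_j)$. These numbers are distinct for $\lambda^n$-almost all $(q_1,\ldots,q_n)$,
so we may integrate the inequality against $\lambda^n$.
Let $I_\delta$ be defined like $I$, with $\max(|J(q)-J(q')|,\delta)$ in place of $|J(q)-J(q')|$.
We obtain
\[
\log|\Delta_n|\leq8n^2I_\delta-4n(n-1)I-24n^2\log R+O_\delta(n\log n).
\]
Divide by $n^2$ and let $n\to\infty$. Then let $\delta\to0$, so that
$I_\delta\to I$ by monotone convergence.
\end{proof}

\section{Non-vanishing of the $p$-adic regulator}
\subsection{The values $B_{p-2}(1/3)$}
\begin{thm}\label{main-thm}
The set $\mathcal P$ has lower natural density greater than $1/21$,
and lower logarithmic density at least $1/10$.
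\end{thm}
\begin{proof}
By Corollary \ref{lower-cor}, Proposition \ref{arch-prop} and \eqref{num-eq},
we have for all large $n$
\begin{equation}\label{key-eq}
\sum_{p\in\mathcal P}w(p/n)\log p\geq11.4\,n.
\end{equation}
Take $n=\lfloor x/42\rfloor$ and use $w\leq17/3$. This gives
\[
\liminf_{x\to\infty}\frac{\#\{p\in\mathcal P:p\leq x\}}{x/\log x}
\geq\frac{3\cdot11.4}{17\cdot42}=\frac{34.2}{714}>\frac1{21}.
\]
Next, divide \eqref{key-eq} by $n^2\log n$ and sum over all large $n\leq N$.
The right side becomes $11.4\log\log N+O(1)$.
On the left side, \eqref{w-eq} and a Riemann sum show that
\[
\sum_{n\geq2}\frac{w(p/n)\log p}{n^2\log n}=\frac{114+o(1)}p\qquad(p\to\infty).
\]
Therefore $\sum_{p\in\mathcal P,\,p\leq42N}1/p\geq(1/10-o(1))\log\log N$.
\end{proof}

\subsection{The dilogarithm and the $p$-adic $L$-function}
We need the following properties of $\Li_2$ (\cite{Co}, \cite[\S2]{Bes}).
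Let $\zeta\neq\pm1$ be a root of unity of order prime to $p$. Then
\[
\Li_2(\zeta^{-1})=-\Li_2(\zeta),\qquad\Li_2(\zeta^2)=2\Li_2(\zeta)+2\Li_2(-\zeta).
\]
Moreover $\Li_2(\zeta)-p^{-2}\Li_2(\zeta^p)$ lies in $\Z_p[\zeta]$, and
\begin{equation}\label{fin-eq}
\Li_2(\zeta)-p^{-2}\Li_2(\zeta^p)\equiv\frac1{1-\zeta^p}\sum_{k=1}^{p-1}\frac{\zeta^k}{k^2}\pmod p.
\end{equation}

\begin{lem}\label{dilog-lem}
Let $p\geq5$. Write $\zeta_6=-\rho$ and $\sqrt{-3}=\rho-\rho^2$.
Then $p^{-2}\Li_2(\zeta_6)$ lies in $\Z_p[\rho]$, and
\[
p^{-2}\Li_2(\zeta_6)\equiv\frac{\chi(p)\sqrt{-3}}{12}B_{p-2}(1/3)\pmod p.
\]
\end{lem}
\begin{proof}
Put $m=\lfloor p/3\rfloor$ and $H=\sum_{j=1}^mj^{-2}$.
Modulo $p$, the integer $m+1$ is $2/3$ if $\chi(p)=1$, and $1/3$ if $\chi(p)=-1$. Thus
\[
H\equiv\sum_{j=1}^mj^{p-3}=\frac{B_{p-2}(m+1)}{p-2}\equiv\frac{\chi(p)}2B_{p-2}(1/3).
\]
Split the sum $\sum_{k<p}k^{-2}\equiv0$ according to the class of $k$ modulo $3$.
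The class of $0$ gives $H/9$. So does the class of $p$, by the symmetry $k\mapsto p-k$.
The class of $2p$ therefore gives $-2H/9$. For $\zeta=\rho$, the congruence \eqref{fin-eq} reads
\[
(p^2-\chi(p))\,p^{-2}\Li_2(\rho)\equiv\frac H9\cdot\frac{1+\rho^p-2\rho^{2p}}{1-\rho^p}
=\frac{\chi(p)\sqrt{-3}}9H.
\]
The two functional equations give $\Li_2(-\rho)=-\frac32\Li_2(\rho)$, and the lemma follows.
\end{proof}

\begin{cor}\label{main-cor}
There is a set of primes, of lower natural density greater than $1/21$ and lower logarithmic
density at least $1/10$, on which the following hold.
\begin{enumerate}
\item $v_p(\Li_2(\zeta_6))=2$.
\item $L_p(s,\chi\omega^{-1})\in\Z_p^\times$ for all $s\in\Z_p$.
\item The syntomic regulator at each place above $p$ is injective on
$K_3(\Q(\sqrt{-3}))\otimes\Q_p$.
\end{enumerate}
\end{cor}
\begin{proof}
Take the set $\mathcal P$ for $\beta=0$. Then (1) follows from Lemma \ref{dilog-lem}.
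The character $\chi\omega^{-1}$ has conductor $3p$. So the values of $L_p(s,\chi\omega^{-1})$
on $\Z_p$ are integral and congruent to each other modulo $p$ (\cite[Theorem 5.12]{Wa}).
At $s=3-p$ the value is
\[
(1-\chi(p)p^{p-3})L(3-p,\chi)\equiv\tfrac19B_{p-2}(1/3)
\]
by \eqref{const-eq}. This gives (2).
The space in (3) has dimension one by Borel's theorem, and the regulator sends
$[\zeta_6]$ to $\pm\Li_2(\zeta_6)$ by \cite{BdJ}. So (3) follows from (1).
\end{proof}

\section{Appendix: the integral $I$}
Here we evaluate the integral of \S\ref{arch-sect} and prove \eqref{num-eq}.
Let $\Gamma\subset\mathrm{PSL}_2(\R)$ be generated by $\Gamma_0(3)$ and $\tau\mapsto-1/(3\tau)$,
and let $\Gamma_\infty$ be its subgroup of integral translations.
The function $J$ is $\Gamma$-invariant and holomorphic on the upper half plane $\mathfrak H$.
It has a simple pole at the only cusp of $\Gamma$.
Hence it identifies $\Gamma\backslash\mathfrak H$ with $\C$.

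For $C>0$, let $N(C)$ be the number of double cosets in
$\Gamma_\infty\backslash\Gamma/\Gamma_\infty$ with lower left entry $\pm C$.
The bottom rows of elements of $\Gamma$ are $(3k,d)$ with $\gcd(3k,d)=1$,
and $(\sqrt3k,\sqrt3d)$ with $\gcd(k,3d)=1$. So, with Euler's function $\phi$,
\[
N(3k)=\phi(3k),\qquad N(\sqrt3k)=\phi(k)\quad\text{if }3\nmid k,
\]
and $N(C)=0$ for all other $C$.

\begin{prop}
Let $y=1/8$ and $\psi(x)=\arccos x-x\sqrt{1-x^2}$. Then
\[
I=2\pi y+4\pi\sum_{0<C<1/y}\frac{N(C)}{C^2}\psi(Cy).
\]
\end{prop}
\begin{proof}
Note that $R=\exp(-2\pi y)$. Let $\tau=x+iy$ be a point which is not elliptic.
The function $q(J(q)-J(\tau))$ is holomorphic on the unit disc and equals $1$ at $q=0$.
Its zeros are simple, and lie at $\exp(2\pi i\gamma\tau)$ for $\gamma\in\Gamma_\infty\backslash\Gamma$.
Jensen's formula gives
\[
\int\log|J(q)-J(\tau)|\,d\lambda(q)
=2\pi y+2\pi\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}(\operatorname{Im}\gamma\tau-y)_+.
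\]
Integrate over $0\leq x\leq1$. The trivial coset contributes nothing.
After unfolding, a double coset with lower left entry $C$ contributes
\[
2\pi\int_{\R}\left(\frac y{C^2(x^2+y^2)}-y\right)_+dx.
\]
This equals $4\pi\psi(Cy)/C^2$ if $Cy<1$, and $0$ otherwise.
\end{proof}

Five values of $C$ occur. The last row of the table is rounded upwards.
\[
\begin{array}{c|ccccc}
C&\sqrt3&3&2\sqrt3&6&4\sqrt3\\ \hline
N(C)/C^2&1/3&2/9&1/12&1/18&1/24\\
\psi(C/8)&1.1412&0.8388&0.7327&0.2267&0.0906
\end{array}
\]
Thus the sum in the proposition is less than $0.6443$.
Since $-24\log R=6\pi$, we conclude that
\[
4I-24\log R<\pi(7+16\cdot0.6443)<54.38,
\]
which is \eqref{num-eq}.

\begin{thebibliography}{GSWZ}
\bibitem[BDKW]{BDKW} Balakrishnan, J., Dan-Cohen, I., Kim, M., Wewers, S.,
\emph{A non-abelian conjecture of Tate--Shafarevich type for hyperbolic curves}.
Math. Ann. \textbf{372} (2018), 369--428.

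\bibitem[BB]{BB} Bertrand, D., Beukers, F.,
\emph{\'Equations diff\'erentielles lin\'eaires et majorations de multiplicit\'es}.
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{18} (1985), 181--192.

\bibitem[Bes]{Bes} Besser, A.,
\emph{Finite and $p$-adic polylogarithms}.
Compositio Math. \textbf{130} (2002), 215--223.

\bibitem[BdJ]{BdJ} Besser, A., de Jeu, R.,
\emph{The syntomic regulator for the $K$-theory of fields}.
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{36} (2003), 867--924.

\bibitem[Beu]{Beu} Beukers, F.,
\emph{Irrationality proofs using modular forms}.
Ast\'erisque \textbf{147--148} (1987), 271--283.

\bibitem[BC]{BC} Bost, J.-B., Charles, F.,
\emph{Quasi-projective and formal-analytic arithmetic surfaces}. arXiv:2206.14242.

\bibitem[Ca]{Ca} Calegari, F.,
\emph{Irrationality of certain $p$-adic periods for small $p$}.
Int. Math. Res. Not. (2005), no. 20, 1235--1249.

\bibitem[CDT]{CDT} Calegari, F., Dimitrov, V., Tang, Y.,
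\emph{The linear independence of $1$, $\zeta(2)$, and $L(2,\chi_{-3})$}. arXiv:2408.15403.

\bibitem[Co]{Co} Coleman, R.,
\emph{Dilogarithms, regulators and $p$-adic $L$-functions}.
Invent. Math. \textbf{69} (1982), 171--208.

\bibitem[GSWZ]{GSWZ} Garoufalidis, S., Scholze, P., Wheeler, C., Zagier, D.,
\emph{The Habiro ring of a number field}. arXiv:2412.04241.

\bibitem[KZ]{KZ} Kaneko, M., Zagier, D.,
\emph{A generalized Jacobi theta function and quasimodular forms}.
In: The moduli space of curves, Progr. Math. 129, Birkh\"auser, 1995, 165--172.

\bibitem[Mi]{Mi} Miyake, T., \emph{Modular forms}. Springer, 1989.

\bibitem[NW]{NW} \emph{More than one quarter of primes are non-Wolstenholme}.
Preprint (2026), arXiv:2612.34727.

\bibitem[Se]{Se} Serre, J.-P.,
\emph{Formes modulaires et fonctions z\^eta $p$-adiques}.
In: Modular functions of one variable III, Lecture Notes in Math. 350, Springer, 1973, 191--268.

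\bibitem[Sh]{Sh} Shidlovskii, A. B., \emph{Transcendental numbers}.
De Gruyter Studies in Math. 12, de Gruyter, 1989.

\bibitem[Wa]{Wa} Washington, L., \emph{Introduction to cyclotomic fields}.
Second edition, Graduate Texts in Math. 83, Springer, 1997.
\end{thebibliography}
\end{document}
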